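\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{example}{Example}
\begin{document}

\title{A countable exceptional set for the disjointness of rescalings of a translation flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that for every ergodic translation flow and every measure preserving transformation $S$, the time-$t$ map of the flow is disjoint from $S$ for all but countably many $t$. In particular, a translation flow has only countably many scales of self-similarity.
\end{abstract}

\section{Introduction and statement of theorems}
Let $M$ be a compact Riemann surface with a nonzero Abelian differential $\omega$. In the complement of the zeros there are coordinates in which $\omega=dz$. Motion with unit speed in a fixed direction of these coordinates defines a \emph{translation flow} $\varphi=(\varphi_t)$ on the set of points whose trajectories never meet a zero. The directional billiard flows in a rational polygon are examples. By an invariant measure we mean an invariant probability measure on this set. Normalized area is one. There may be others, even if every trajectory is dense.

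A \emph{system} is an invertible measure preserving transformation of a standard probability space. A \emph{joining} of two systems $(Z,m,T)$ and $(Y,\nu,S)$ is a $T\times S$-invariant measure on $Z\times Y$ with marginals $m$ and $\nu$. Following Furstenberg \cite{Fu}, the systems are \emph{disjoint} if $m\times\nu$ is their only joining. The same definitions apply to flows. Disjoint systems have no nontrivial common factor.

For $s\neq0$ the \emph{rescaling} of a flow $\varphi$ by $s$ is the flow $\varphi^s=(\varphi_{st})_{t\in\R}$. The number $s$ is a \emph{scale of self-similarity} if $\varphi^s$ is isomorphic to $\varphi$. These scales form a multiplicative group $I(\varphi)$. For a horocycle flow it contains every positive number. For the translation flow along an orientable invariant foliation of a pseudo-Anosov map it contains the even powers of the dilatation.

Fr\k{a}czek and Lema\'nczyk \cite{FL} posed the problem of describing the groups $I(\varphi)$, and in particular of deciding whether such a group can be uncountable and of Lebesgue measure zero. They proved that $I(\varphi)$ has measure zero for every weakly mixing translation flow. Among abstract flows, uncountable meager groups do occur, as was shown by Danilenko and Ryzhikov \cite{DR} and by Danilenko \cite{D}. Surface flows without self-similarities were found in \cite{FL} and \cite{Ku}. Disjointness of rescalings has since been studied for several classes of surface flows \cite{KLU}, \cite{BK}, \cite{BU}. For example, Berk and Kanigowski \cite{BK} treat the rational rescalings of typical translation flows whose roof function has an additional discontinuity. In a related direction, Chaika \cite{C} proved that any ergodic system is disjoint from almost every interval exchange.

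For an arbitrary translation flow, the measure zero theorem of \cite{FL} is to our knowledge the best bound available. It leaves open whether a translation flow can be isomorphic to uncountably many of its rescalings. We prove that it cannot, in the following stronger form.

\begin{theorem}\label{th:main}
Let $\varphi$ be any translation flow, equipped with any ergodic invariant measure, and let $S$ be any system. Then $\varphi_t$ is disjoint from $S$ for all but countably many $t\in\R$.
\end{theorem}

There is no Diophantine or weak mixing hypothesis, and $S$ need not be ergodic. The conclusion is optimal: if $D\subset\R$ is any countable set, then $S=\prod_{t\in D}\varphi_t$ has each $\varphi_t$, $t\in D$, as a factor.

\begin{corollary}\label{cor:scales}
Let $\varphi$ be a translation flow with an ergodic invariant measure. For any measure preserving flow $\psi$, and in particular for $\psi=\varphi$, the rescaling $\varphi^s$ is disjoint from $\psi$ for all but countably many $s$. The group $I(\varphi)$ is countable. It is also countable with respect to area, whether or not area is ergodic.
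\end{corollary}

\begin{corollary}\label{cor:product}
Let $\varphi$ and $\psi$ be uniquely ergodic translation flows on $M$ and $M'$. For all $s$ outside a countable set, every orbit $(\varphi_{st}x,\psi_ty)_{t\geq0}$ of the product flow is equidistributed in $M\times M'$.
\end{corollary}

Rescaling multiplies all return times to a transversal by the same factor. Our argument allows them to vary independently, and it uses only the growth of the number of itineraries. Let $X\subset\{1,\dots,d\}^\Z$ be a subshift and let $p(n)$ be the number of words of length $n$ that occur in $X$. We say that $X$ has \emph{linear complexity} if $p(n)\leq Kn$ for some integer $K$ and all $n\geq1$. Fix an ergodic shift invariant probability measure $\mu$ on $X$. For a vector $h\in\R_+^d$ with positive entries, let $T^h$ be the special flow over $(X,\mu)$ with roof function $x\mapsto h_{x_0}$. For $v\in\R^d$ put
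$$A(v)=\int_X v_{x_0}\,d\mu(x).$$
Thus $A(h)$ is the area under the roof. We write $|v|$ for the Euclidean norm.

\begin{theorem}\label{th:heights}
Suppose that $X$ has linear complexity, and let $S$ be any system. Let $E$ be the set of $h\in\R^d_+$ for which the time-one map $T^h_1$ is not disjoint from $S$. Then for every $\epsilon>0$ the set $E$ is a countable union of sets, on each of which
\begin{equation}\label{eq:flat}
|A(h)-A(h')|\leq\epsilon|h-h'|.
\end{equation}
Consequently $E$ has Hausdorff dimension at most $d-1$, and it meets each line on which $A$ is nonconstant in a countable set.
\end{theorem}

We begin by representing translation flows symbolically. We then give a criterion for a joining to be the product measure, in terms of weak limits of the flow that contain a multiple of the identity.

Such limits come from partial rigidity, which was found for interval exchanges by Katok \cite{Ka} and was extended to subshifts of low complexity by Creutz \cite{Cr}. We need to know in addition that partial rigidity times leave no large gaps on the logarithmic scale. We prove this by counting words.

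Finally, suppose that uncountably many time maps had nontrivial joinings with $S$. By separability, two of these joinings, at times $t$ and $t+\delta$, would be very close. The $k$th iterates of the two maps differ by the time $k\delta$. Whatever $\delta$ is, we can choose $k$ comparable to $1/|\delta|$ so that $kt$ is near a partial rigidity time. This yields the invariance required by the criterion.

\section{Interval exchanges and special flows}
It is convenient to place all the flows $T^h$ on one space. Let $\sigma$ be the shift on $X$ and let $Z=X\times[0,1)$. Under $T^h$, the second coordinate of $(x,\theta)$ increases with speed $1/h_{x_0}$, and $(x,1)$ is identified with $(\sigma x,0)$. We regard each vector $v\in\R^d$ as the function $v(x,\theta)=v_{x_0}$ on $Z$. The flow $T^h$ preserves the ergodic probability measure
$$dm_h=\frac{h}{A(h)}\,d\mu\,d\theta .$$
For $t>0$ we have
\begin{equation}\label{eq:ray}
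T^h_t=T^{h/t}_1,\qquad m_h=m_{h/t}.
\end{equation}
Any two of these flows have the same orbits, and their times are related by
\begin{equation}\label{eq:timechange}
T^{h'}_kz=T^h_uz,\qquad\text{where}\quad k=\int_0^u\frac{h'}{h}(T^h_tz)\,dt .
\end{equation}

We recall why a translation flow with an ergodic measure is isomorphic to some $T^h$ over a subshift of linear complexity. The surface is a finite union of periodic cylinders and minimal components, bounded by saddle connections; see \cite{MT}. If the measure is carried by a closed orbit, we take $d=1$. Otherwise it is carried by a minimal component. The first return map $R$ to a segment in that component, perpendicular to the flow, is an interval exchange without periodic points. We may choose its intervals $I_1,\dots,I_d$ so that the return time is a constant $h_a$ on $I_a$.

Assign to each point the sequence of intervals that its $R$-orbit visits, and let $X$ be the closure of the set of these sequences. The first $n$ symbols are constant on the intervals cut out by the first $n$ preimages of the $d-1$ division points. Hence $p(n)\leq(d-1)n+1\leq dn$.

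The coding is injective. Indeed, the points with a given itinerary form an interval on which every power of $R$ is a translation. If its length were positive, two of its images would overlap. They would then have the same itinerary and so coincide, giving periodic points. We take for $\mu$ the image in $X$ of the normalized transverse measure, and the coding gives the required isomorphism.

\begin{example}
Let $R$ be the exchange of two intervals given by rotation through an irrational $\beta\in(0,1)$. The vector $v=(\beta,\beta-1)$ represents the coboundary $Rx-x$, and $A(v)=0$. Cohomologous roof functions give isomorphic flows. So for $S=T^h_1$ the set $E$ contains every positive vector on the line $h+\R v$. Thus the dimension bound in Theorem~\ref{th:heights} can be attained, and lines on which $A$ is constant must be excluded.
\end{example}

\section{Joinings and weak limits}
In this section $(T_t)$ is any ergodic flow on a standard probability space $(Z,m)$, and $(Y,\nu,S)$ is a system. We write $U_tf=f\circ T_t$ and $Vg=g\circ S$. A joining $\rho$ of $T_1$ and $S$ determines an operator $J:L^2(m)\to L^2(\nu)$ by
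$$\langle Jf,g\rangle=\int f(z)\overline{g(y)}\,d\rho(z,y).$$
This operator has norm one, takes nonnegative functions to nonnegative functions, fixes the constants, and satisfies
\begin{equation}\label{eq:intertwine}
JU_k=V^kJ\qquad(k\in\Z).
\end{equation}
We have $\rho=m\times\nu$ exactly when $J$ vanishes on the functions of mean zero.

We call an operator $P$ on $L^2(m)$ a \emph{partially rigid limit} if it is the weak limit of a sequence $U_{t_j}$, and there is $\alpha>0$ such that $Pf\geq\alpha f$ for all $f\geq0$. The use of weak limits of this kind to study surface flows goes back to Ryzhikov \cite{R}; see also \cite{FL}.

\begin{proposition}\label{prop:criterion}
Suppose that there are arbitrarily small numbers $\tau\neq0$, for each of which some partially rigid limit $P$ satisfies
\begin{equation}\label{eq:invariance}
JPU_\tau=JP .
\end{equation}
Then $\rho=m\times\nu$.
\end{proposition}

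\begin{proof}
First let $e$ be an eigenfunction of the flow, $U_te=\exp(2\pi i\lambda t)\,e$, with frequency $\lambda\neq0$. Any weak limit of the operators $U_t$ multiplies $e$ by a scalar of modulus one. Choose $\tau$ with $0<|\lambda\tau|<1$ and apply (\ref{eq:invariance}) to $e$. Since $\exp(2\pi i\lambda\tau)\neq1$, we get
\begin{equation}\label{eq:eigen}
Je=0 .
\end{equation}

Now fix one pair $\tau,P$ satisfying (\ref{eq:invariance}), and let $f$ have mean zero. We have $JPf=JPU_{j\tau}f$ for all $j\geq0$. By the mean ergodic theorem $JPf=JPf_0$, where $f_0$ is the projection of $f$ to the $U_\tau$-invariant functions. The map $t\mapsto U_tf_0$ is periodic, so $f_0$ is an orthogonal sum of eigenfunctions of the flow. The term of frequency zero vanishes by ergodicity. The operator $P$ multiplies each remaining term by a scalar, so (\ref{eq:eigen}) gives $JPf=0$.

It follows that $JPf=\int f\,dm$ for every $f\in L^2(m)$. For nonnegative $f$ and $g$ we obtain
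$$\alpha\langle Jf,g\rangle\leq\langle JPf,g\rangle=\int f\,dm\int g\,d\nu .$$
Hence $\rho\leq\alpha^{-1}m\times\nu$. So $J$ is an integral operator with bounded kernel, and is therefore compact.

Finally, let $f$ be orthogonal to all eigenfunctions of the flow, including the constants. Its spectral measure on $\R$ has no atoms, and neither does the image of this measure in $\R/\Z$. By Wiener's lemma there are integers $k_j$ with $U_{k_j}f\to0$ weakly. Compactness and (\ref{eq:intertwine}) give
$$\|Jf\|=\|V^{k_j}Jf\|=\|JU_{k_j}f\|\to0 .$$
Together with (\ref{eq:eigen}), this shows that $J$ vanishes on all functions of mean zero.
\end{proof}

\section{Subshifts of linear complexity}
From now on $X$ is a subshift with $p(n)\leq Kn$ and $\mu$ is an ergodic measure on $X$. In this section $h\in\R^d_+$ is fixed and $U_tf=f\circ T^h_t$.

\begin{proposition}\label{prop:rigid}
There are constants $\alpha>0$ and $C\geq1$, and times $t_n$ with
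$$n/C\leq t_n\leq Cn\qquad\text{for all large }n,$$
such that for all nonnegative $f,g\in L^2(m_h)$,
$$\liminf_{n\to\infty}\,\langle U_{t_n}f,g\rangle\geq\alpha\langle f,g\rangle .$$
In particular, the limit of any weakly convergent sequence $U_{t_{n_j}}$ with $n_j\to\infty$ is a partially rigid limit.
\end{proposition}

We deduce this from a statement about words, which does not involve $h$. The \emph{content} of a word is the vector in $\Z^d$ that counts the occurrences of each symbol in it.

\begin{proposition}\label{prop:words}
For every large $n$ there are an integer $q$ with $n\leq q\leq4Kn$, a vector $c\in\Z^d$, and a set $B\subset X$ with $\mu(B)\geq1/(12K^2)$, such that for all $x\in B$:
\begin{enumerate}
\item[(1)] $x_{i+q}=x_i$ for $0\leq i<n$;
\item[(2)] the word $x_0\cdots x_{q-1}$ has content $c$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\mu$ is carried by a periodic orbit, take for $B$ that orbit and for $q$ the least multiple of the period with $q\geq n$. So assume that it is not. Then for almost every $x$ the sequence $x_0x_1x_2\cdots$ is not periodic. Indeed, the set $F$ on which this sequence has a given period satisfies $\sigma F\subset F$. Hence $F$ has the same measure as $\bigcap_{j\geq0}\sigma^jF$, which is a finite set of periodic points.

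Put $N=6Kn$. For a word $w=w_0\cdots w_{N-1}$ let $[w]$ be the set of $x$ with $x_0\cdots x_{N-1}=w$. Call $w$ \emph{repetitive} if it has a period at most $n$. At least one of the following two cases occurs.

\medskip
\noindent\emph{Case (a): the words of length $N$ that are not repetitive carry measure at least $1/2$.}
One of them, $w$, has
$$\mu[w]\geq\frac1{2KN}=\frac1{12K^2n}.$$
Consider the subwords of $w$ of length $3n$ that begin at the positions $0,1,\dots,3Kn$. Since $p(3n)\leq3Kn$, two of them are equal, say those at $i$ and $i+q_0$, where $1\leq q_0\leq3Kn$. Thus the subword of length $q_0+3n$ that begins at $i$ has period $q_0$.

Let $q$ be the least multiple of $q_0$ with $q\geq n$. Then $q<q_0+n\leq4Kn$, and
\begin{equation}\label{eq:repeat}
w_{j+q}=w_j\qquad(i\leq j<i+2n).
\end{equation}
Set $B=\bigcup_{j=i}^{i+n-1}\sigma^j[w]$. The sets in this union are disjoint, because an intersection would give $w$ a period less than $n$. So $\mu(B)\geq1/(12K^2)$. Property (1) follows from (\ref{eq:repeat}). So does property (2), since the subwords of $w$ of length $q$ that begin at $i,\dots,i+n-1$ are cyclic permutations of each other.

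\medskip
\noindent\emph{Case (b): the repetitive words of length $N$ carry measure at least $1/2$.}
We use the theorem of Fine and Wilf \cite{FW} in the following form: two sequences with periods at most $n$ that agree in $2n$ consecutive places are equal. In particular, a repetitive word $w$ extends to a unique two-sided sequence with period at most $n$. We call the shift orbit of this sequence the \emph{pattern} of $w$.

We claim that the repetitive words with $\mu[w]>0$ have at most $3K$ patterns. For each such pattern choose a word $w$ with $\mu[w]>0$, and a point $x\in[w]$ such that $x_0x_1\cdots$ is not periodic. Let $b\geq N$ be the first nonnegative position at which $x$ differs from the periodic extension of $w$. Consider the $n$ words of length $3n$
$$x_{b-j}\cdots x_{b-j+3n-1},\qquad 2n\leq j<3n .$$
The first $2n$ symbols of such a word determine a sequence with period at most $n$, and hence the pattern. The number $j$ is then determined as the first position at which the word departs from this sequence. So all these words, over all patterns and all $j$, are different. Since $p(3n)\leq3Kn$, the claim follows.

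Consequently there is a pattern such that the set $B$ of those $x$ for which $x_0\cdots x_{N-1}$ has this pattern satisfies $\mu(B)\geq1/(6K)$. Let $q$ be the least multiple of its period with $q\geq n$. Then $q<2n$, so $q+n\leq N$ and (1) holds. Property (2) holds because $x_0\cdots x_{q-1}$ consists of a fixed number of full periods.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Let $h_-$ and $h_+$ be the least and greatest entries of $h$. With $q$, $c$ and $B$ as in Proposition~\ref{prop:words}, define
$$t_n=\sum_a c_ah_a,\qquad Z_n=B\times[0,1),\qquad \alpha=\frac{h_-}{12K^2h_+}.$$
Then $h_-n\leq t_n\leq4Kh_+n$ and $m_h(Z_n)\geq\alpha$.

By approximation we may assume that $f$ and $g$ are bounded, and that $f(x,\theta)$ depends only on $\theta$ and $x_{-\ell},\dots,x_\ell$ for some $\ell$. Let $z=(x,\theta)\in Z_n$. Properties (1) and (2) give $T^h_{t_n}z=(\sigma^qx,\theta)$.

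Put $L=(n-1)h_-$. For $0\leq r\leq L$, property (1) shows that
$$T^h_rz=(\sigma^ix,\theta'),\qquad T^h_{t_n+r}z=(\sigma^{q+i}x,\theta')$$
with the same $\theta'$ and the same $i\in\{0,\dots,n-1\}$. The function $f$ takes the same value at these two points if $\ell\leq i<n-\ell$. The remaining $r$ form a set of length at most $2\ell h_+$.

Using the invariance of $m_h$ and the nonnegativity of $f$ and $g$, we obtain
\begin{align*}
\langle U_{t_n}f,g\rangle
&=\int_Z\frac1L\int_0^Lf(T^h_{t_n+r}z)\,g(T^h_rz)\,dr\,dm_h\\
&\geq\int_{Z_n}\frac1L\int_0^L(fg)(T^h_rz)\,dr\,dm_h-O(1/n).
\end{align*}
By the mean ergodic theorem, the last inner average tends in $L^2(m_h)$ to the constant $\langle f,g\rangle$. The right side is therefore $m_h(Z_n)\langle f,g\rangle+o(1)$, as required.
\end{proof}

\section{Proof of Theorems~\ref{th:main} and~\ref{th:heights}}
We prove Theorem~\ref{th:heights} first. For every $h\in E$ choose a joining of $T^h_1$ and $S$ other than the product measure; no measurability of this choice is needed. Let $J_h:L^2(m_h)\to L^2(\nu)$ be its operator and $J_h^*$ the adjoint. The spaces $L^2(m_h)$ all coincide with $H=L^2(Z,d\mu\,d\theta)$, with norms that are equivalent locally uniformly in $h$.

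We give $E$ a topology that takes the joinings into account. (The Polish topology on $I(\varphi)$ in \cite{DR} similarly takes the isomorphisms into account.) Choose dense sequences $(f_i)$ in $H$ and $(g_i)$ in $L^2(\nu)$. The map
$$h\mapsto\big(h,\ (J_hf_i)_i,\ (J_h^*g_i)_i\big)$$
sends $E$ injectively into the separable metrizable space $\R^d\times L^2(\nu)^\N\times H^\N$. Pulling back a metric makes $E$ a separable metric space $(E,D)$. If $D(h^j,h)\to0$, then $h^j\to h$, and both $J_{h^j}\to J_h$ and $J_{h^j}^*\to J_h^*$ strongly.

The main step is to show that if $h^j,h\in E$, $h^j\neq h$ and $D(h^j,h)\to0$, then
\begin{equation}\label{eq:tangent}
\frac{A(h^j-h)}{|h^j-h|}\to0 .
\end{equation}
Suppose that this fails, and put $\delta_j=|h^j-h|$. After passing to a subsequence we have
$$v^j:=\frac{h^j-h}{\delta_j}\to v,\qquad A(v)\neq0 .$$
Write $J=J_h$, $J_j=J_{h^j}$ and $U_tf=f\circ T^h_t$. We will verify the hypothesis of Proposition~\ref{prop:criterion} for $J$.

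Fix $\kappa>0$. Let $t_n$ and $C$ be given by Proposition~\ref{prop:rigid} for the vector $h$, and set
$$n_j=\lfloor\kappa/\delta_j\rfloor,\qquad k_j=\lfloor t_{n_j}\rfloor .$$
Along a further subsequence,
$$\delta_jk_j\to\kappa'\in[\kappa/C,C\kappa],\qquad t_{n_j}-k_j\to r,\qquad U_{t_{n_j}}\to P\ \text{ weakly},$$
where $P$ is a partially rigid limit. Since $t\mapsto U_t$ is strongly continuous,
\begin{equation}\label{eq:first}
U_{k_j}\to PU_{-r}\quad\text{weakly}.
\end{equation}
Define
$$\tau=\kappa'\,\frac{A(v)}{A(h)}\neq0 .$$

We next compute the corresponding limit for the flows $T^{h^j}$. By (\ref{eq:timechange}) we have $T^{h^j}_{k_j}z=T^h_{u_j(z)}z$, where
$$k_j-u_j(z)=\delta_j\int_0^{u_j(z)}\frac{v^j}{h}(T^h_tz)\,dt .$$
The integrands are uniformly bounded, so $u_j(z)/k_j\to1$ and $\delta_ju_j(z)\to\kappa'$. Moreover $v^j/h\to v/h$ uniformly, and $\int(v/h)\,dm_h=A(v)/A(h)$. The Birkhoff ergodic theorem therefore gives
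$$k_j-u_j(z)\to\tau\qquad\text{for almost every }z .$$

Let $f$ be bounded and uniformly Lipschitz along the orbits of $T^h$. Such functions are dense in $H$, as one sees by averaging bounded functions over short time intervals. By bounded convergence, $f\circ T^{h^j}_{k_j}-U_{k_j-\tau}f\to0$ in $H$. So (\ref{eq:first}) implies
\begin{equation}\label{eq:second}
f\circ T^{h^j}_{k_j}\to PU_{-r-\tau}f\quad\text{weakly}.
\end{equation}

The joinings allow us to compare these two limits. Let $g\in L^2(\nu)$. We apply (\ref{eq:intertwine}) to both $J_j$ and $J$, and use the facts that $V$ is unitary and $J_jf\to Jf$. This gives
\begin{align*}
\int\big(f\circ T^{h^j}_{k_j}\big)\,\overline{J_j^*g}\;dm_{h^j}
&=\langle V^{k_j}J_jf,g\rangle\\
&=\langle V^{k_j}Jf,g\rangle+o(1)
=\langle JU_{k_j}f,g\rangle+o(1).
\end{align*}
We have $J_j^*g\to J^*g$ in $H$, and $dm_{h^j}/dm_h\to1$ uniformly. Hence by (\ref{eq:second}) the left side tends to $\langle JPU_{-r-\tau}f,g\rangle$. By (\ref{eq:first}) the right side tends to $\langle JPU_{-r}f,g\rangle$. Thus $JPU_{-r-\tau}=JPU_{-r}$, and multiplying on the right by $U_{r+\tau}$ gives
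$$JP=JPU_\tau .$$

Since $\kappa$ was arbitrary and $0<|\tau|\leq C\kappa|A(v)|/A(h)$, Proposition~\ref{prop:criterion} applies. It shows that the joining chosen at $h$ is the product measure. This contradiction proves (\ref{eq:tangent}).

Now fix $\epsilon>0$. For $i\geq1$, let $E_i$ be the set of $h\in E$ such that (\ref{eq:flat}) holds for every $h'\in E$ with $D(h,h')<1/i$. By (\ref{eq:tangent}) the sets $E_i$ cover $E$. By separability, each $E_i$ is a countable union of pieces of $D$-diameter less than $1/i$. Any two points of one piece satisfy (\ref{eq:flat}).

If $A(v)\neq0$ and $\epsilon<|A(v)|/|v|$, then a line with direction $v$ meets each piece at most once. For small $\epsilon$, each piece is also the graph of a Lipschitz function over a subset of the hyperplane $A=0$, and so has Hausdorff dimension at most $d-1$. This proves Theorem~\ref{th:heights}.

\medskip
For Theorem~\ref{th:main}, represent $\varphi$ as a flow $T^h$ as in Section~2. By (\ref{eq:ray}), for $t>0$ the map $\varphi_t$ fails to be disjoint from $S$ exactly when $h/t\in E$. The function $A$ is nonconstant on the line $\R h$, so this happens for only countably many $t$. For negative $t$ we apply the same result to $S^{-1}$, since the joinings of $\varphi_t$ with $S$ are those of $\varphi_{-t}$ with $S^{-1}$. This proves Theorem~\ref{th:main}.

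\subsection{Proof of the corollaries}
A joining of the flows $\varphi^s$ and $\psi$ is also a joining of the maps $\varphi_s$ and $\psi_1$. So the first assertion of Corollary~\ref{cor:scales} is Theorem~\ref{th:main} with $S=\psi_1$. The second follows because the graph of an isomorphism carries a joining other than the product measure.

Consider next the area measure. On each minimal component it is a finite combination of ergodic measures; see \cite{MT}. If there is a minimal component, then $\varphi$ has a finite and nonempty set of ergodic components of positive area. For $s\in I(\varphi)$, the flow $\varphi^s$ on one of them is isomorphic to the flow $\varphi$ on one of them. By the first assertion there are only countably many such $s$. If there is no minimal component, then almost every orbit is closed and there are finitely many periods. An isomorphism preserves the largest period, so $|s|=1$. This proves Corollary~\ref{cor:scales}.

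For Corollary~\ref{cor:product}, take $s\neq0$ such that $\varphi^s$ and $\psi$ are disjoint. Let $\rho$ be a weak limit, along a sequence $L\to\infty$, of the uniform measures on the orbit segments $(\varphi_{st}x,\psi_ty)_{0\leq t\leq L}$. By unique ergodicity, the marginals of $\rho$ are the normalized areas of $M$ and $M'$. For fixed $t$, each of the maps $\varphi_{st}$ and $\psi_t$ is defined and continuous outside finitely many closed segments. Hence their product is continuous off a closed set of $\rho$-measure zero, and it follows that it preserves $\rho$. So $\rho$ is a joining of $\varphi^s$ and $\psi$, and must be the product measure. This proves Corollary~\ref{cor:product}.

\end{document}
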